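\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Definition}{Definition}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\hdeg}{hdeg}
\DeclareMathOperator{\adeg}{adeg}
\DeclareMathOperator{\tdeg}{tdeg}
\DeclareMathOperator{\indeg}{indeg}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\KK}{\mathbb K}

\begin{document}
\title[Fibonacci bounds for the homological degree]{Fibonacci bounds for the regularity of Ext modules and the homological degree}
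\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homological degree of a graded module of dimension $d$ is bounded in terms of its
Castelnuovo-Mumford regularity, with the Fibonacci number $\phi_{d+1}$ in place of the exponent
$2^{(d-1)^2}$ of Chardin, Ha and Hoa. In its basic form the bound has the optimal exponent for
$d\leq 4$, and for $d\geq 2$ no exponent below $3^{\lfloor (d-2)/3\rfloor}$ is possible.
The method also gives Fibonacci exponents for the regularity of Ext modules, and replaces
$2^{n-2}$ by $\phi_{n-1}$ in the classical regularity bound for ideals in $n$ variables.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $R=k[x_1,\ldots,x_n]$ is a standard graded polynomial ring over a field and $M\neq 0$
is a finitely generated graded $R$-module, minimally generated by $\mu(M)$ elements. We study how
large the homological degree of $M$ can be when its regularity is given. Set $d:=\dim M$ and
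$\delta:=\reg(M)-\indeg(M)$, and assume $d>0$.

Vasconcelos \cite[page 261]{Va} asked for a bound that is polynomial in the regularity.
Chardin, Ha and Hoa \cite[Theorem 5.1]{CHH} found one:
$$
\hdeg(M)\leq \left[\mu(M)\binom{\delta+n}{n}\right]^{2^{(d-1)^2}}.
$$
We know of no later improvement of this exponent. Let $\phi_1=\phi_2=1$, $\phi_3=2$, $\phi_4=3,\ldots$
be the Fibonacci numbers, and let $C:=2^{65}$. Our main result, Theorem \ref{main}, gives
$$
\hdeg(M)\leq \left[C\mu(M)\binom{\delta+n}{n}\right]^{\phi_{d+1}}.
$$
If $M$ has positive depth, regularity $r$ and Hilbert polynomial $P$, it likewise replaces the bound
$P(r)^{2^{(d-1)^2}}$ of \cite{CHH} by $[CP(r)]^{\phi_{d+1}}$. For $d=3,4,5$ the exponent drops from
$16$, $512$, $65536$ to $3$, $5$, $8$. The constant $C$ is not optimized, so the older bound may be
numerically smaller for small data.

Both estimates follow from
\begin{equation}\label{basic}
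\hdeg(M)\leq [CB(\delta+1)]^{\phi_{d+1}},
\end{equation}
where $B$ is the length of $M$ modulo a linear system of parameters. We show that the exponent in
\eqref{basic} is optimal for $d\leq 4$, and that for $d\geq 2$ it cannot be lowered below
$3^{\lfloor (d-2)/3\rfloor}$. The best exponent is therefore $2^{\Theta(d)}$, with a growth rate
between $3^{1/3}=1.44\ldots$ and $(1+\sqrt5)/2=1.61\ldots$. We do not determine this rate.

A second group of results concerns regularity. If $n\geq2$ and $I$ is a homogeneous ideal generated in degrees at
most $D$, the bound of Galligo, Giusti and Caviglia-Sbarra \cite{CS} is $\reg(I)\leq (2D)^{2^{n-2}}$.
It was refined and extended to modules in \cite{CFN} and \cite{CDS}. For degrees of syzygies, an
exponent of order $(\sqrt3)^n$ goes back to Lazard \cite{La2}. We prove
$$
\reg(R/I)\leq (CD)^{\phi_{n-1}},
$$
and a bound of the same shape for every module and all the iterated Ext modules that enter its
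homological degree (Theorem \ref{regiter}). In four variables the bound is quadratic, which matches an
example of Caviglia \cite{Ca}. The regularity of $\Ext^i_R(M,R)$ was estimated in terms of that of $M$ in
\cite{HHy}, \cite{BJL} and \cite{CHH}. The exponent in \cite{CHH} is $2^{d-2}$, and in
Corollary \ref{regext} it is $\phi_{d-1}$, which is optimal for $d\leq 5$. Our examples follow the idea of
Mayr and Meyer \cite{MM}. Yap's version \cite{Y} of their construction squares the degree with about
two new variables, while ours cubes it with three.

The proof in \cite{CHH} estimates the iterated Ext modules one after the other, so that the
exponents multiply. Here they are all treated at once, modulo one regular sequence $f_1,f_2,\ldots$ of
annihilators. Linear algebra modulo $f_1,\ldots,f_c$ produces minors whose degree is about
$\mu(M)D\prod_{i\leq c}\deg f_i$, if $M$ is presented in degrees between $0$ and $D$. After division by their greatest
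common divisor, a device found in Lazard's work \cite{La1,La2}, these minors vanish only in
codimension two. They therefore supply $f_{c+2}$ rather than $f_{c+1}$, and the Fibonacci recursion results.

Section \ref{A} shows that reduction modulo the $f_i$ retains the Ext modules. Section \ref{B}
contains the linear algebra. In Section \ref{Csec} we construct the $f_i$ and bound regularities.
The homological degree is bounded in Section \ref{D}, and Section \ref{E} gives the examples.
Field extension does not affect the invariants involved, so we assume that $k$ is infinite.

\section{Annihilators of Tor modules and Koszul complexes}\label{A}

In this section modules are graded, and factorizations are taken in the derived category of
graded $R$-modules, with maps of degree zero. Fix a regular sequence $f_1,\ldots,f_c$ of forms, with $c\geq0$.
For $s\geq1$, let $K_s$ be the Koszul complex on $f_1^s,\ldots,f_c^s$. It resolves
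$Q_s:=R/(f_1^s,\ldots,f_c^s)$. The transition map $K_{s+1}\to K_s$ multiplies the basis element indexed by
$I\subseteq\{1,\ldots,c\}$ by $\prod_{i\in I}f_i$.

We call a module $N$ \emph{adapted} if $f_i\Tor_j^R(N,Y)=0$ for $1\leq i\leq c$, all $j\geq i$ and all graded
modules $Y$. The next two lemmas form an explicit Artin-Rees statement for such modules. The use of
annihilators of homology to obtain uniform Artin-Rees bounds comes from \cite{Hu} and \cite{AHS}.

We will use the following fact. Consider a composite of $c$ filtered maps between modules whose
filtrations have $c$ factors. If each map is zero on the factors, then the composite is zero.

\begin{Lemma}\label{torinj}
Let $N$ be adapted and $q>c$. Let $\iota_s:\Tor^R_q(N,Y)\to\Tor^R_q(N\otimes K_s,Y)$ be induced by
$R\subseteq K_s$. Then

(1) $\iota_s$ is injective for $s>c$,

(2) the image of $\Tor^R_q(N\otimes K_{s+c},Y)$ in $\Tor^R_q(N\otimes K_s,Y)$ lies in the image of $\iota_s$.
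\end{Lemma}

\begin{proof}
Set $T_q(s):=\Tor_q^R(N\otimes(K_s/R),Y)$. The Koszul degree gives a filtration of $T_q(s)$ whose factors are
subquotients of $\bigoplus_{|I|=p}\Tor^R_{q-p}(N,Y)$, for $1\leq p\leq c$. If $|I|=p$, then
$\min I\leq c-p+1\leq q-p$. So the transition maps vanish on the factors, and $T_q(s+c)\to T_q(s)$ is zero for
every $q>c$. Both claims now follow from the exact sequences
$$
T_{q+1}(s)\to\Tor^R_q(N,Y)\to\Tor^R_q(N\otimes K_s,Y)\to T_q(s),
$$
which are compatible with the transition maps.
\end{proof}

\begin{Lemma}\label{AR}
Let $N$ be adapted and $\lambda\geq\lambda_c:=2^{c+1}-c-2$. The transition map
$N\otimes K_{s+\lambda}\to N\otimes K_s$ factors through the augmentation
$N\otimes K_{s+\lambda}\to N\otimes Q_{s+\lambda}$. In particular it is zero on $H_p$ for $p>0$.
\end{Lemma}

\begin{proof}
It suffices to treat $\lambda=\lambda_c$. The case $c=0$ is trivial. Assume the statement for $c$, and let $N$
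be adapted to $f_1,\ldots,f_c,g$. We keep the notation $K_s$, $Q_s$ for the first $c$ forms.
Set $b:=s+\lambda_c$ and $a:=b+\lambda_c+c+1=s+\lambda_{c+1}$.

By induction, the projection $\rho:N\otimes Q_a\to N\otimes Q_b$ factors as
$$
N\otimes Q_a\to N\otimes K_{b+c}\to N\otimes K_b\to N\otimes Q_b.
$$
Since $g$ kills $\Tor^R_{c+1}(N,Y)$, Lemma \ref{torinj}(2) gives $g\Tor^R_{c+1}(\rho,Y)=0$.
Take $Y=Q_a/g^aQ_a$. For a $Q_a$-module $X$ we have $\Tor^R_{c+1}(X,Y)\simeq(0:_Xg^a)$, naturally and up to
shift. Hence $g\rho$ vanishes on $(0:_{N\otimes Q_a}g^a)$.

Write $K(g^s)$ for the Koszul complex on $g^s$. Again by induction, the transition map for the longer sequence
factors as
$$
N\otimes K_a\otimes K(g^a)\to N\otimes Q_a\otimes K(g^a)\xrightarrow{\ \theta\ }
N\otimes Q_b\otimes K(g^b)\to N\otimes K_s\otimes K(g^s).
$$
On $H_1$ the map $\theta$ is $g^{a-b}\rho$, which is zero there. Let $U$ and $V$ be the source and target of
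$\theta$. They have homology in degrees $0$ and $1$ only, so a map $H_1(U)[1]\to V$ is determined by its effect
on $H_1$. The triangle $H_1(U)[1]\to U\to H_0(U)$ then shows that $\theta$ factors through
$H_0(U)=N\otimes Q_a/g^aQ_a$.
\end{proof}

We say that a module $X$ \emph{dominates $N$ at level $s$} if the natural map $N\to N\otimes K_s$ factors
through $X$. The point of this notion is that it passes to Ext modules.

\begin{Proposition}\label{dominate}
Set $\lambda:=2^{c+1}$ and $\nu:=(2c+1)\lambda$.

(1) If $N$ is adapted, then $N\otimes Q_{s+\lambda}$ dominates $N$ at level $s$.

(2) Assume that $\Ext^j_R(N,R)$ is adapted for all $j\geq q$, and that $X$ dominates $N$ at level $m:=s+\nu$.
Then $\Ext^q_R(X,Q_m)$ dominates $\Ext^q_R(N,R)$ at level $s$.
\end{Proposition}

\begin{proof}
Claim (1) is immediate from Lemma \ref{AR}. For (2), set $E:=\Ext^q_R(N,R)$ and $G:=\tau_{>q}\RHom_R(N,R)$.
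We have $\Ext_R^q(N,Q_t)=H^q(\RHom_R(N,R)\otimes K_t)$, and $K_t$ sits in cohomological degrees $\leq0$.
This gives exact sequences
$$
H^{q-1}(G\otimes K_t)\to E\otimes Q_t\to\Ext^q_R(N,Q_t)\to H^q(G\otimes K_t).
$$
The outer terms have filtrations with $c$ factors, each a subquotient of some
$H_p(\Ext^j_R(N,R)\otimes K_t)$ with $p>0$ and $j>q$. By Lemma \ref{AR}, the transition from $t+c\lambda$ to $t$ is
zero on the outer terms.

Let $U_t$ be the image of $E\otimes Q_t$ in $\Ext^q_R(N,Q_t)$. Then $\Ext^q_R(N,Q_{t+2c\lambda})$ maps into
$U_{t+c\lambda}$, and the projection $E\otimes Q_{t+c\lambda}\to E\otimes Q_t$ factors through $U_{t+c\lambda}$.
Taking $t=s+\lambda$ and applying Lemma \ref{AR} to $E$, we factor the natural map as
$$
E\to\Ext^q_R(N,Q_m)\to U_{t+c\lambda}\to E\otimes Q_t\to E\otimes K_s.
$$
Finally, the differential of $\Hom_R(K_m,Q_m)$ is zero, so $\Ext^q_R(N\otimes K_m,Q_m)\to\Ext^q_R(N,Q_m)$ is a
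split surjection. It factors through $\Ext^q_R(X,Q_m)$, which therefore has $\Ext^q_R(N,Q_m)$ as a direct
summand.
\end{proof}

\section{Estimates on heights of Ext modules}\label{B}

We keep $f_1,\ldots,f_c$, assume $c<n$, and set $S:=k[x_{c+1},\ldots,x_n]$, with fraction field $\KK$.
Gradings on modules are ignored in this section. The letter $\pi$ denotes an irreducible polynomial of $S$,
taken up to a scalar. For a finite $S$-module $N$ with torsion submodule $T$, set
$$
\tdeg(N):=\sum_\pi\deg(\pi)\,\ell(T_{(\pi)}).
$$

We use the height of a subspace in the sense of Schmidt \cite{Sc}. Scale the Pl\"ucker coordinates of
$V\subseteq\KK^p$ to be polynomials without common factor, and let $h(V)$ be their largest degree. For a matrix
$\Phi$ over $S$, let $h(\Phi)$ be the largest degree of a minor of any size, including the empty minor $1$.

\begin{Lemma}\label{height}
Let $V\subseteq\KK^p$ and $V'\subseteq\KK^q$ be subspaces, $W:=V\cap S^p$, and $\Phi$ a $q\times p$ matrix over $S$.

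(1) $h(V^\perp)=h(V)$ and $h(V\oplus V')\leq h(V)+h(V')$. Adding to $\Phi$ a matrix with entries in $k$ does not
increase $h(\Phi)$.

(2) Both $h(\Phi V)$ and $\tdeg(S^q/\Phi W)$ are at most $h(V)+h(\Phi)$.

(3) $h(V\cap\Phi^{-1}V')\leq h(V)+h(V')+h(\Phi)$.

(4) For each $\pi$ there is $g\in S$, prime to $\pi$ and of degree at most $h(V)$, that kills the functors
$\Ext^i_S(S^p/W,-)$ and $\Tor_i^S(S^p/W,-)$ for all $i>0$.
\end{Lemma}

\begin{proof}
(1) The coordinates of $V^\perp$ are those of $V$ up to sign. The non-zero coordinates of $V\oplus V'$ are products of
those of $V$ and $V'$. The minors of the modified matrix are $k$-linear combinations of minors of $\Phi$.

(2) Choose coordinate functions that restrict to a basis of the dual of $V\cap\ker\Phi$, and let $V_1$ be their
common kernel in $V$. Then $\Phi$ maps $V_1$ isomorphically onto $\Phi V$. Contracting the Pl\"ucker vector of $V$
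with these functions gives a Pl\"ucker vector of $V_1$, so $h(V_1)\leq h(V)$.

Let $\omega$ be the Pl\"ucker vector of $V_1$ with coprime coordinates. Then $(\bigwedge\Phi)(\omega)$ is a
Pl\"ucker vector of $\Phi V$ with coordinates of degree at most $h(V)+h(\Phi)$. This bounds $h(\Phi V)$.
Over each $S_{(\pi)}$, the vector $\omega$ generates the top exterior power of $W_1:=V_1\cap S^p$. By elementary
divisors, $\tdeg(S^q/\Phi W_1)$ is the degree of the greatest common divisor of the coordinates of
$(\bigwedge\Phi)(\omega)$. As $\Phi W_1\subseteq\Phi W$ have the same rank, the torsion of $S^q/\Phi W_1$ maps onto
that of $S^q/\Phi W$.

(3) The orthogonal of this subspace is the image of $V^\perp\oplus V'^\perp$ under the matrix $(1\ \Phi^T)$, which
has height $h(\Phi)$. Apply (1) and (2).

(4) Let $g$ be one of the coprime coordinates of $V$ that is not divisible by $\pi$, and let $I$ be its index set.
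Let $\rho$ be the projection of $\KK^p$ onto $V$ along the coordinate axes outside $I$. By Cramer's rule $g\rho$ has
entries in $S$. So $g(1-\rho)$ induces a map $S^p/W\to S^p$ whose composite with $S^p\to S^p/W$ is multiplication
by $g$.
\end{proof}

A \emph{frame} is an $R$-module with a finite $S$-basis in which $f_1,\ldots,f_c$ act by matrices with entries in
$k$. Direct sums of frames are frames, and so is $F^*:=\Hom_S(F,S)$ with the dual basis. A \emph{lattice} in a
frame $F$ is an $R$-submodule $W$ such that $F/W$ has no $S$-torsion. We set $h(W):=h(W\otimes_S\KK)$.

\begin{Definition}
A \emph{model of height at most $h$} is a module $Z/\Phi W$, where $\Phi:F'\to F$ is an $R$-linear map of frames,
$W\subseteq F'$ and $Z\subseteq F$ are lattices with $\Phi W\subseteq Z$, and $h(Z),h(W),h(\Phi)\leq h$.

An $R$-module $N$, finite over $S$, has \emph{complexity at most $h$} if there is a model $N_0$ of height at most $h$
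with the following property. For each $\pi$ there is $g\in S$, prime to $\pi$ and of degree at most $h$, such that
multiplication by $g$ on $N$ factors $R$-linearly through $N_0$.
\end{Definition}

\begin{Proposition}\label{complexity}
Let $N$ have complexity at most $h$. Then

(1) $\tdeg(N)\leq 2h$,

(2) for each $\pi$, some polynomial in $S$, prime to $\pi$ and of degree at most $5(c+1)h$, kills
$\Tor^R_j(N,-)$ for all $j\geq c+2$,

(3) $\Ext^q_R(N,Q_m)$ has complexity at most $2^{c+4}h$, for all $q$ and $m$.
\end{Proposition}

\begin{proof}
Let $N_0=Z/\Phi W$ be as in the definition. Each $N_{(\pi)}$ is a direct summand of $(N_0)_{(\pi)}$, and
$N_0\subseteq F/\Phi W$. So (1) follows from Lemma \ref{height}(2).

Set $W_0:=W\cap\ker\Phi$, a lattice of height at most $2h$. Fix $\pi$, and let $g$ be as in the definition. Let $\gamma$
be the product of the three polynomials that Lemma \ref{height}(4) attaches to $Z$, $W$ and $W_0$. It is prime to
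$\pi$ and has degree at most $4h$.

We will use that every $R$-module $X$ is resolved by the Koszul complex of $R\otimes_SX$ on the elements
$x_i\otimes1-1\otimes x_i$, $1\leq i\leq c$. It follows that $\Tor_j^R(X,Y)$ has a filtration whose factors are
subquotients of sums of copies of $\Tor^S_{j-p}(X,Y)$, for $0\leq p\leq c$. It also follows that
\begin{equation}\label{duality}
\RHom_R(X,R)\simeq\RHom_S(X,S)[-c]
\end{equation}
as complexes of $R$-modules, when $X$ is finite over $S$.

(2) The exact sequences
$$
0\to W/W_0\to Z\to N_0\to0,\qquad 0\to W/W_0\to F'/W_0\to F'/W\to0
$$
and the isomorphism $\Tor_j^S(Z,-)\simeq\Tor^S_{j+1}(F/Z,-)$ show that $\gamma$ kills $\Tor^S_j(N_0,-)$ for $j\geq2$.
So $g\gamma$ kills $\Tor^S_j(N,-)$ for $j\geq2$, and $(g\gamma)^{c+1}$ has the required property.

(3) The complex $L:\ W_0\to W\to Z$ resolves $N_0$. Consider the complex
$$
L^\vee:\quad F^*/Z^\perp\xrightarrow{\ \Phi^T\ }F'^*/W^\perp\longrightarrow F'^*/W_0^\perp
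$$
and the natural $R$-linear map $L^\vee\to\Hom_S(L,S)\to\RHom_S(N_0,S)$. For a lattice $U$ in a frame $G$, the
cohomology modules of the cone of $G^*/U^\perp\to\RHom_S(U,S)$ are the $\Ext^i_S(G/U,S)$ with $i>0$. Hence
$\gamma$ kills the cohomology of the cone of $L^\vee\to\RHom_S(N_0,S)$. After tensoring with $K_m$, the cohomology of
the cone is killed by $\gamma^{c+1}$. By \eqref{duality} we get a map
$$
N_1:=H^{q-c}(L^\vee\otimes K_m)\to\Ext^q_R(N_0,Q_m)
$$
whose kernel and cokernel are killed by $\gamma^{c+1}$. Multiplication by $\gamma^{2c+2}$ on its target therefore
factors through $N_1$. So does multiplication by $g\gamma^{2c+2}$ on $\Ext^q_R(N,Q_m)$, and this polynomial has
degree at most $(8c+9)h\leq2^{c+4}h$.

The module $N_1$ does not depend on $\pi$, and it remains to see that it is a model. The $i$-th term of
$L^\vee\otimes K_m$ is a sum of at most $2^c$ terms of $L^\vee$. So it is $G^i/U^i$, with $G^i$ a frame and $U^i$ a
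lattice of height at most $2^{c+1}h$. The differential is induced by an $R$-linear map $\Psi^i:G^i\to G^{i+1}$.
The $f_j$ act on frames by constant matrices, so $\Psi^i$ is the sum of a constant matrix and at most $2^c$ blocks
$\pm\Phi^T$ in disjoint rows and columns. Thus $h(\Psi^i)\leq2^ch$. For $i=q-c$ we have
$$
N_1=(\Psi^i)^{-1}(U^{i+1})\big/(\Psi^{i-1}\ \ 1)(G^{i-1}\oplus U^i),
$$
which is a model of height at most $3\cdot2^ch$ by Lemma \ref{height}.
\end{proof}

\section{Annihilators of small degree and regularity of Ext modules}\label{Csec}

In this section $M$ has a graded presentation $F_1\xrightarrow{A}F_0\to M\to0$, where $F_0$ has rank $\mu$ and the
basis elements of $F_0$ and $F_1$ have degrees in $[0,D]$, with $D\geq1$. For
$J=\{j_1<\cdots<j_t\}\subseteq\{0,\ldots,n\}$, set
$$
M_J:=\Ext_R^{j_t}(\cdots\Ext_R^{j_2}(\Ext_R^{j_1}(M,R),R)\cdots,R),\qquad M_\emptyset:=M.
$$
For $i\geq1$, let $\fa_i$ be the homogeneous ideal of elements that kill $\Tor_j^R(M_J,Y)$ for all $j\geq i$, all
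graded $Y$ and all $J\subseteq\{0,\ldots,i-1\}$. Taking for $Y$ the graded Matlis dual of $R$, we see that $\fa_i$
kills $\Ext^j_R(M_J,R)$ for these $j$ and $J$. Hence
\begin{equation}\label{kills}
\fa_iM_J=0\quad\text{whenever }\max J\geq i.
\end{equation}
So $\fa_i$ kills $\Tor^R_j(M_J,Y)$ for $j\geq i$ and \emph{every} $J$. In particular $\fa_i\subseteq\fa_{i+1}$.

Define integers by $\sigma_0=b_1=\mu D$ and
$$
b_i:=2^{4i^2}\sigma_{i-2}\ \ (i\geq2),\qquad a_i:=b_i+a_1+\cdots+a_{i-1},\qquad\sigma_i:=a_i\sigma_{i-1}.
$$

\begin{Lemma}\label{fib}
We have $a_i\leq2^{5i^2}\sigma_{i-2}$ for $i\geq2$, and
$2^{5(i^2+6i+13)}\sigma_i\leq(C\mu D)^{\phi_{i+2}}$ for $i\geq0$.
\end{Lemma}

\begin{proof}
The $b_i$ increase, so $a_i\leq2^{i-1}b_i$, which gives the first claim. The polynomial $q(i):=5(i^2+6i+13)$
satisfies $q(i)+5i^2=q(i-1)+q(i-2)$. Hence $u_i:=2^{q(i)}\sigma_i$ satisfies $u_i\leq u_{i-1}u_{i-2}$.
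Moreover $u_0=C\mu D$ and $u_1=2^{100}(\mu D)^2\leq u_0^2$.
\end{proof}

Let $c<n$. A sequence of forms $f_1,\ldots,f_c$, together with a choice of coordinates $x_1,\ldots,x_n$, is
\emph{admissible} if
$$
f_i\in\fa_i\quad\text{and}\quad f_i-x_i^{a_i}\in(x_{i+1},\ldots,x_n)\qquad\text{for }1\leq i\leq c.
$$
The reverse lexicographic initial term of $f_i$ is then $x_i^{a_i}$. So for $j\leq c$ the forms
$f_1,\ldots,f_j,x_{j+1},\ldots,x_n$ are a system of parameters, and $R$ is free over the subalgebra they generate,
with basis the monomials $x^\alpha=x_1^{\alpha_1}\cdots x_j^{\alpha_j}$, $0\leq\alpha_i<a_i$. All the $M_J$ are
adapted to an admissible sequence, and its initial segments are admissible.

\begin{Lemma}\label{start}
If $f_1,\ldots,f_c$ is admissible, then $M\otimes Q_m$ has complexity at most $(3m)^c\sigma_c$.
\end{Lemma}

\begin{proof}
Let $j\leq c$ and let $x^\alpha$ be one of the basis monomials above. Expand the products $ux^\alpha$, for all $u\in R$ of
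degree at most $D$, with coefficients in $k[f_1,\ldots,f_j][x_{j+1},\ldots,x_n]$. Let $\epsilon_j(\alpha)$ be the
largest degree in $x_{j+1},\ldots,x_n$ of these coefficients. Thus $\epsilon_0=D$.

Let $j<c$ and $0\leq\beta<a_{j+1}$. If $\beta+\epsilon_j(\alpha)<a_{j+1}$, then multiplying the expansion of $ux^\alpha$ by
$x_{j+1}^\beta$ already gives an expansion in the next basis, so
$\epsilon_{j+1}(\alpha,\beta)\leq\epsilon_j(\alpha)$. There are at most $\epsilon_j(\alpha)$ other values of $\beta$.
For them, homogeneity gives $\epsilon_{j+1}(\alpha,\beta)\leq D+a_1+\cdots+a_{j+1}\leq2a_{j+1}$. Therefore
$\sum_\beta\epsilon_{j+1}(\alpha,\beta)\leq3a_{j+1}\epsilon_j(\alpha)$, and
$$
\sum_\alpha\epsilon_c(\alpha)\leq3^cDa_1\cdots a_c.
$$

The $S$-basis $x^\alpha f_1^{t_1}\cdots f_c^{t_c}$, $0\leq t_i<m$, makes $Q_m$ a frame. In the matrix of multiplication by $u$,
the column $(\alpha,t)$ has entries of degree at most $\epsilon_c(\alpha)$. On the dual frame $Q_m^*$ the same bound
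holds for the rows. As $Q_m$ is a graded Gorenstein ring, $Q_m^*\simeq Q_m$ as $R$-modules. So $M\otimes Q_m$ is the
cokernel of
$$
\Phi:=A\otimes1:\ F_1\otimes Q_m^*\to F_0\otimes Q_m^*.
$$
Adding the degree bounds over all rows gives $h(\Phi)\leq\mu m^c\sum_\alpha\epsilon_c(\alpha)\leq(3m)^c\sigma_c$.
\end{proof}

\begin{Lemma}\label{XJ}
Let $f_1,\ldots,f_c$ be admissible and $J\subseteq\{0,\ldots,c+1\}$. Then $M_J$ is dominated at level $c+1$ by a
module $X_J$ of complexity at most
$$
h_c:=2^{4(c+1)(c+2)}\sigma_c.
$$
It is obtained from a module $M\otimes Q_m$ by applying at most $c+2$ functors $\Ext^q_R(-,Q_{m'})$, where $m$ and
all the $m'$ are at most $2^{3c+4}$.
\end{Lemma}

\begin{proof}
Apply Proposition \ref{dominate}(1) to $M$ at level $c+1+|J|\nu$. Then apply Proposition \ref{dominate}(2) once for
each element of $J$, lowering the level by $\nu$ each time. Since $\nu\leq2^{2c+2}$, all the indices used are at most
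$(c+4)\nu\leq2^{3c+4}$. By Lemma \ref{start} and Proposition \ref{complexity}(3), the resulting module has
complexity at most $2^{(c+4)(c+2)}2^{(3c+6)c}\sigma_c=h_c$.
\end{proof}

\begin{Proposition}\label{exists}
There is an admissible sequence of length $n-1$.
\end{Proposition}

\begin{proof}
Let $1\leq i\leq n-1$ and assume that $f_1,\ldots,f_{i-1}$ is admissible. We first find a form $g\in\fa_i$ of degree
$b_i$ that is a non zero-divisor modulo $(f_1,\ldots,f_{i-1})$.

Let $i=1$, and let $\Delta$ be a non-zero minor of $A$ whose size is the rank of $A$. By Cramer's rule,
multiplication by $\Delta$ on $M$ factors through $F_0$. Dually, multiplication by $\Delta$ on $\Hom_R(M,R)$ factors through
a free module. So $\Delta\in\fa_1$. As $\deg\Delta\leq\mu D$, a multiple of $\Delta$ will do.

Let $i=c+2\geq2$. We use only the initial segment $f_1,\ldots,f_c$, with $S=k[x_{c+1},\ldots,x_n]$. For
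$J\subseteq\{0,\ldots,c+1\}$ and $j\geq c+2$, Lemmas \ref{torinj}(1) and \ref{XJ} embed $\Tor_j^R(M_J,Y)$ in
$\Tor_j^R(X_J,Y)$. Fix $\pi$ and multiply the polynomials that Proposition \ref{complexity}(2) gives for the
$2^{c+2}$ modules $X_J$. The product $g_\pi$ lies in $\fa_i\cap S$, is prime to $\pi$, and has degree at most
$$
2^{c+2}\cdot5(c+1)h_c\leq2^{2c+5}h_c\leq b_{c+2}.
$$
The $g_\pi$ have no common factor, and $Q_1$ is finite over $S$. Hence the $g_\pi$ and $f_1,\ldots,f_c$ lie in no
common prime of $R$ of height at most $c+1$. Since $\fa_i$ is homogeneous and $a_c\leq b_i$, no such prime contains
the degree $b_i$ part of $\fa_i$. A general element $g$ of this part avoids the associated primes of
$(f_1,\ldots,f_{c+1})$.

In both cases $R/(f_1,\ldots,f_{i-1},g)$ has dimension $n-i$ and is finite over $k[x_i,\ldots,x_n]$. After a
linear change of $x_i,\ldots,x_n$, which preserves the admissibility of $f_1,\ldots,f_{i-1}$, the ring
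$R/(f_1,\ldots,f_{i-1},g,x_{i+1},\ldots,x_n)$ is an Artinian complete intersection. It vanishes in degree
$a_i=a_1+\cdots+a_{i-1}+b_i$. So some form $f_i\in(f_1,\ldots,f_{i-1},g)\subseteq\fa_i$ is congruent to $x_i^{a_i}$
modulo $(x_{i+1},\ldots,x_n)$.
\end{proof}

\begin{Theorem}\label{regiter}
If $n\geq2$, then $\reg(M_J)\leq(C\mu D)^{\phi_{n-1}}$ for every $J$. In particular,
$\reg(R/I)\leq(CD)^{\phi_{n-1}}$ for every homogeneous ideal $I$ generated in degrees at most $D$.
\end{Theorem}

\begin{proof}
Take an admissible sequence of length $c=n-1$, so that $S=k[x_n]$. The complex $K_{c+1}\otimes k$ has zero
differential. Hence $\Tor^R(M_J,k)$ embeds in $\Tor^R(M_J\otimes K_{c+1},k)$, and therefore in $\Tor^R(X_J,k)$.
This gives $\reg(M_J)\leq\reg(X_J)$, and the latter may be computed over $S$.

For a bounded complex $X$ of finite graded $S$-modules, let $w(X)$ be the largest absolute value of an internal degree in
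$\Tor^S(X,k)$. As $S$ is hereditary, $X$ is quasi-isomorphic to the sum of its shifted cohomology modules, so
$w(H^q(X))\leq w(X)$. Set $a:=a_1+\cdots+a_c\leq2a_c$. The complex $F_1\otimes Q_m\to F_0\otimes Q_m$ gives
$w(M\otimes Q_m)\leq D+ma$. The isomorphism \eqref{duality} shifts internal degrees by $c$, so tensoring it with
$K_m$ gives
$$
w(\Ext^q_R(X,Q_m))\leq w(X)+c+ma
$$
for every graded $R$-module $X$ that is finite over $S$. Since $D\leq a_c$ and $c\leq a_c$, Lemma \ref{XJ} yields
$$
\reg(X_J)\leq w(X_J)\leq(c+3)\cdot3\cdot2^{3c+4}a_c\leq2^{4c+7}a_c.
$$
For $c=1$ this is $2^{11}\mu D$. For $c\geq2$, Lemma \ref{fib} bounds it by
$2^{5c^2+4c+7}\sigma_{c-2}\leq(C\mu D)^{\phi_c}$.
\end{proof}

We now drop the assumptions on the presentation of $M$.

\begin{Remark}\label{noether}
Let $l_1,\ldots,l_d$ be a linear system of parameters of $M$, and set $R':=k[l_1,\ldots,l_d]$ and
$B:=\dim_kM/(l_1,\ldots,l_d)M$. As in \cite{CHH}, we regard $M$ as an $R'$-module. This changes neither local
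cohomology nor degrees, and $\Ext^i_R(M,R)\simeq\Ext^{i-n+d}_{R'}(M,R')(n-d)$. So regularity and homological degree
are unchanged as well. Once $M$ is shifted to have initial degree $0$, it has a presentation over $R'$ with $\mu=B$ and
$D=\delta+1$.
\end{Remark}

Theorem \ref{regiter}, applied over $R'$, gives the following.

\begin{Corollary}\label{regext}
If $d\geq2$, then for every $i$,
$$
\reg(\Ext^i_R(M,R))+\indeg(M)+n-d\leq[CB(\delta+1)]^{\phi_{d-1}}.
$$
\end{Corollary}

\section{Bounds for the homological degree}\label{D}

\begin{Definition}[{\cite[Definition 9.4.1]{Va}}]
For a module of finite length, $\hdeg$ is the length. If $\dim M=d>0$, then
$$
\hdeg(M)=\deg(M)+\sum_{i=0}^{d-1}\binom{d-1}{i}\hdeg(\Ext_R^{n-i}(M,R)).
$$
\end{Definition}

Let $\fm$ be the maximal graded ideal of $R$. Set $\overline M:=M/H^0_\fm(M)$ and $\bar r:=\reg(\overline M)$, and let $P_M$ be
the Hilbert polynomial of $M$. The definition gives $\hdeg(M)=\hdeg(\overline M)+\dim_kH^0_\fm(M)$.

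\begin{Theorem}\label{main}
Let $M$ be a finitely generated graded $R$-module of dimension $d>0$. Let $\delta=\reg(M)-\indeg(M)$, let $B$ be the
length of $M$ modulo a linear system of parameters, and let $C=2^{65}$. Then

(1) $\hdeg(M)\leq[CB(\delta+1)]^{\phi_{d+1}}$,

(2) $\hdeg(M)\leq\dim_kH^0_\fm(M)+[CP_M(\bar r)]^{\phi_{d+1}}$,

(3) $\hdeg(M)\leq\left[C\mu(M)\binom{\delta+n}{n}\right]^{\phi_{d+1}}$.
\end{Theorem}

The theorem rests on an estimate that involves only a presentation of $M$.

\begin{Proposition}\label{hdegpres}
If $M$ is presented as in Section \ref{Csec}, then $\hdeg(M)\leq(C\mu D)^{\phi_{n+1}}$.
\end{Proposition}

\begin{proof}
A module $\Ext^j_R(N,R)$ has codimension at least $j$, and $\hdeg(N)$ involves only those $j$ that exceed the
codimension of $N$. Unfolding the recursion therefore gives
$$
\hdeg(M)=\sum_{J\subseteq\{1,\ldots,n\}}w_J\deg(M_J),\qquad 0\leq w_J\leq2^{n^2}.
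$$
We claim that $\deg(M_J)\leq2h_{n-1}$. Let $M_J\neq0$ have codimension $e$. If $e=0$, then $J=\emptyset$ and
$\deg(M)\leq\mu$. Let $e>0$. By local duality at the primes of height $e$, the modules $M_J$ and $\Ext^e_R(M_J,R)$
have the same codimension and the same degree. Adding $e$ to $J$ if necessary, we may assume that $\max J=e$.

Take an admissible sequence of length $c=e-1$. It kills $M_J$ by \eqref{kills}. So the composite
$M_J\to M_J\otimes K_{c+1}\to M_J\otimes Q_{c+1}$ is an isomorphism, and $M_J$ is a direct summand of $X_J$.
Over $S=k[x_{c+1},\ldots,x_n]$ the module $M_J$ is finite of codimension one. By Proposition \ref{complexity}(1),
$$
\deg(M_J)=\tdeg(M_J)\leq\tdeg(X_J)\leq2h_c\leq2h_{n-1}.
$$
This proves the claim. Hence $\hdeg(M)\leq2^{n^2+n+1}h_{n-1}=2^{5n^2+5n+1}\sigma_{n-1}$, and Lemma \ref{fib} with
$i=n-1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
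(1) Apply Proposition \ref{hdegpres} over the ring $R'$ of Remark \ref{noether}.

(2) We use the truncation $M':=\overline M_{\geq\bar r}$, following \cite{CHH}. It has positive depth, and
$\reg(M')=\indeg(M')=\bar r$. So it is generated over $R'$ by $\dim_k\overline M_{\bar r}=P_M(\bar r)$ elements, and (1)
gives $\hdeg(M')\leq[CP_M(\bar r)]^{\phi_{d+1}}$.

As $\overline M/M'$ has finite length, $\overline M$ and $M'$ have the same degree and the same modules $\Ext^i_R(-,R)$ for
$i\neq n-1$. Moreover $\Ext^{n-1}_R(\overline M,R)\subseteq\Ext^{n-1}_R(M',R)$. These two modules have dimension at most one.
For such modules $\hdeg$ is the length of $H^0_\fm$ plus the constant Hilbert polynomial, so it does not increase on passing to a
submodule. Hence $\hdeg(\overline M)\leq\hdeg(M')$.

(3) This follows from (2), because
\[
\dim_kH^0_\fm(M)+P_M(\bar r)\leq\sum_{j\leq\reg(M)}\dim_kM_j\leq\mu(M)\binom{\delta+n}{n}.\qedhere
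\]
\end{proof}

For $M=R/I$ of regularity $r$ we have $B\leq\binom{r+n-d}{n-d}$. This gives the following answer to Vasconcelos' question.

\begin{Corollary}
If $R/I$ has dimension $d>0$ and regularity $r$, then
$$
\hdeg(R/I)\leq\left[C(r+1)\binom{r+n-d}{n-d}\right]^{\phi_{d+1}}.
$$
\end{Corollary}

\section{Lower bounds for the exponents}\label{E}

In the examples below $d=n$, so that $B=\mu(M)$. In each family $B$ stays bounded, while $\delta+1=D$ tends to infinity.
We use the arithmetic degree \cite{BM}
$$
\adeg(N)=\sum_{\mathfrak p}\ell(H^0_{\mathfrak p}(N_{\mathfrak p}))\deg(R/\mathfrak p).
$$
The primes of height $j$ contribute either $0$ or $\deg\Ext^j_R(N,R)$, so $\adeg(N)\leq\hdeg(N)$.

\begin{Lemma}\label{transpose}
Let $N=\coker(\Psi:R(-D)^b\to R^a)$ be a non-zero torsion module, with $D\geq 1$. Set
$M:=R\oplus\coker(\Psi^T:R(-D)^a\to R^b)$. Then $M$ has dimension $n$ and regularity $D-1$, and it is generated by $b+1$
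elements of degree $0$. Moreover $\Ext^1_R(M,R)\simeq N(D)$ and $\hdeg(M)\geq\adeg(N)$.
\end{Lemma}

\begin{proof}
Since $N$ is torsion, $\Psi^T$ is injective, so it is a minimal free resolution of its cokernel. This gives all the
assertions but the last, which follows from $\hdeg(M)\geq\hdeg(\Ext^1_R(M,R))$.
\end{proof}

\begin{Example}\label{small}
For $n\leq3$, the module $N=R/(x_1^D,\ldots,x_n^D)$ has length $D^n=D^{\phi_{n+1}}$ and regularity $n(D-1)$.

For $n=4$ and $D\geq2$, take Caviglia's example \cite{Ca}
$$
N=k[x,y,s,t]/(x^D,\ y^D,\ xs^{D-1}-yt^{D-1}),
$$
which has regularity $D^2-2$. Let $0\leq m\leq D-2$. The part of $N$ of degree $2D-2-m$ in $x,y$ is the cokernel, over
$k[s,t]$, of the $(m+1)\times(m+2)$ bidiagonal matrix with entries $s^{D-1}$ and $-t^{D-1}$. This is the transpose of the
Hilbert-Burch matrix of $(s^{D-1},t^{D-1})^{m+1}$, so the cokernel has length $(D-1)^2\binom{m+2}{2}$. These parts
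form a submodule of $N$, and therefore
$$
\adeg(N)\geq\dim_kH^0_\fm(N)\geq(D-1)^2\binom{D+1}{3}\sim D^5/6.
$$
\end{Example}

For larger $n$ we start with ungraded modules over a polynomial ring $T$. An \emph{$L$-presentation} is a finite
presentation in which each relation has the form $e_j=v^Le_i$, $e_j=ve_i$ or $e_i=0$, where $v$ is a variable and
$e_i,e_j$ are generators.

\begin{Lemma}\label{cube}
Let $N$ be a torsion $T$-module that has a $p^3$-presentation with $b$ relations. Then there is a torsion
$T[x,y,z]$-module $N'$ that has a $p$-presentation with at most $11b$ relations and the following property. It is graded by
the degree in $x,y,z$, the generators of $N$ are among its generators of degree $0$, and they span a
$T$-submodule isomorphic to $N$.
\end{Lemma}

\begin{proof}
Keep the generators, and the relations of the last two forms. For each relation $e_j=v^{p^3}e_i$, add a generator $\eta$
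of degree $-2p$ and replace the relation by
$$
z\eta=v^py\eta,\qquad xy^p\eta=yz^p\eta,\qquad e_j=x^py^p\eta,\qquad e_i=y^py^p\eta.
$$
With auxiliary generators for the partial products, these become $3+4+2+2$ relations of a $p$-presentation.

The first two relations define the module $T[x,y]\eta/y^p(x-v^{p^2}y)\eta$. Its degree $0$ part is $T$-free, with basis
$y^{2p}\eta$ and the $x^ly^{2p-l}\eta$ for $p<l\leq2p$. In it we have $x^py^p\eta=v^{p^3}y^{2p}\eta$. So in degree $0$
the last two relations identify one basis element with $e_i$ and impose $e_j=v^{p^3}e_i$. Hence $N'_0$ is the direct sum
of $N$ and a free $T$-module. Finally $N'$ is torsion, since $N$ is torsion and $z-v^py$ kills $\eta$.
\end{proof}

\begin{Theorem}\label{lower}
Let $n\geq2$ and $r:=\lfloor(n-2)/3\rfloor$. For every $D\geq2$ there is a graded $R$-module $M$ of dimension $n$ and
regularity $D-1$, generated by at most $5\cdot11^r$ elements of degree $0$, such that
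$$
\hdeg(M)\geq D^{3^r}\qquad\text{and}\qquad\reg(\Ext^1_R(M,R))\geq D^{3^r}-D-2.
$$
\end{Theorem}

\begin{proof}
Set $L:=D^{3^r}$. The module $k[u]/(u^L)$, with generator $e$, has an $L$-presentation with two relations. Apply Lemma
\ref{cube} $r$ times. We get a torsion module in $3r+1$ variables that has a $D$-presentation with at most $2\cdot11^r$
relations. At each step the annihilator of $e$ is graded in the three new variables, and its degree $0$ part is the
previous annihilator. So the final annihilator $\mathfrak b$ contains $u^L$, and it maps onto $(u^L)\subseteq k[u]$ when the
other variables are set to $0$.

Take a new variable $t$, and multiply each term of each relation by the power of $t$ that makes its degree $D$. After
adding unused variables, we obtain a graded torsion $R$-module $N$, generated in degree $0$. The annihilator of $e$ in $N$
dehomogenizes to the ideal generated by $\mathfrak b$. This has two consequences.

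First, for $s\gg0$ the element $e':=t^se$ satisfies $u^Le'=0$ and $u^{L-1}e'\neq0$. If $u$ is nilpotent on a module
$X\neq0$, then localizing at a minimal prime of $X$ shows that $\adeg(uX)<\adeg(X)$. Hence
$\adeg(N)\geq\adeg(Re')\geq L$.

Second, the annihilator of $e$ needs a generator of degree at least $L$, so $\reg(Re)\geq L-1$. Hence
$\widetilde N:=N\oplus N/Re$ has regularity at least $L-2$.

A presentation of $N/Re$ is obtained by deleting the row of $e$. So $\widetilde N$ is a torsion module with at most
$4\cdot11^r$ relations, all of degree $D$. Apply Lemma \ref{transpose} to $\widetilde N$.
\end{proof}

Lemma \ref{transpose}, Example \ref{small} and Theorem \ref{lower} give the following.

\begin{Corollary}
Allow the constant $C$ to depend on $d$. The exponent in Theorem \ref{main}(1) is optimal for $1\leq d\leq4$, and the
exponent in Corollary \ref{regext} is optimal for $2\leq d\leq5$. For every $d\geq2$, neither can be replaced by a number
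smaller than $3^{\lfloor(d-2)/3\rfloor}$.
\end{Corollary}

\begin{Remark}
(i) The same growth occurs for algebras. Let $X$ be an $R$-module with $b\geq2$ generators of degree $0$ and relations of
degree $D$. Identify the generators with the monomials of degree $b-1$ in two new variables $v,w$, and let
$I\subseteq R[v,w]$ be generated by $(v,w)^b$ and the relations. As an $R$-module, $R[v,w]/I$ is the sum of $X(1-b)$ and a
free module generated in degrees at most $b-2$.

Taking $X=M$ in Theorem \ref{lower} gives algebras of dimension $n$ and codimension two, with regularity $D+O(1)$ and
homological degree at least $D^{3^r}$. Taking $X=\widetilde N$ gives ideals generated in degrees at most $D+O(1)$, with
regularity at least $D^{3^r}-2$. Here $n$ is fixed and $D$ grows. So the best exponent of $D$ in a regularity bound for ideals in
$n\geq4$ variables lies between $3^{\lfloor(n-4)/3\rfloor}$ and $\phi_{n-1}$.

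(ii) We do not know whether the exponent $\phi_{d+1}$ in Theorem \ref{main}(1) is optimal for any $d\geq5$.
\end{Remark}

\end{document}
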